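# On the complexity of the word problem in finitely presented solvable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every recursively enumerable language is polynomial time equivalent to the word problem of a finitely presented solvable group. When the language is decidable the group can be taken residually finite. In particular there is a finitely presented, residually finite, solvable group with NP-complete word problem. Earlier simulations of machines in solvable groups store their input in unary, and we prove that no group of their kind has an NP-hard word problem unless the polynomial hierarchy collapses.

## 1 Introduction

Finitely presented groups with NP-complete word problem have been known for over twenty years. To our knowledge it has remained open whether such a group can be solvable, and whether it can be residually finite. We answer both questions by finding a more economical way to write a machine's input inside a solvable group.

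For unrestricted finitely presented groups, Valiev [18] gave a Higman embedding with polynomial time control of the word problem. Sapir, Birget and Rips [16] constructed a group with NP-complete word problem, and Birget [3] one with coNP-complete word problem. At the other extreme, finitely generated linear groups have logspace word problems [10, 17], and hence so do finitely generated metabelian groups [19].

In 1981 Kharlampovich [8] found a finitely presented solvable group with undecidable word problem. Kharlampovich, Myasnikov and Sapir [9] later adapted her construction to give finitely presented, residually finite, solvable groups whose word problems exceed any prescribed recursive time bound. These groups simulate counter machines, so an input reaches the group by the route

$$\text{binary word}\ \mapsto\ \text{unary counter value}\ \mapsto\ \text{group word}. \tag{1}$$

The first step is exponentially expensive. Thus (1) yields hard word problems, but no polynomial time reduction from a given language. We use instead the route

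$$\text{binary word}\ \mapsto\ \text{exponent, built by repeated doubling}\ \mapsto\ \text{group word}. \tag{2}$$

The doubling is done by the Frobenius map in characteristic 2. To solve the word problem we undo it, by repeatedly halving exponents and branching on their parity. This gives our main result.

**Theorem 1.** *For every recursively enumerable language $L\subseteq\{0,1\}^*$ there is a finitely presented solvable group $G_L$, of derived length at most 4, such that*

1. *$L$ reduces to the word problem of $G_L$ by a logspace many-one reduction, and*
2. *the word problem of $G_L$ reduces to $L$ by a polynomial time conjunctive reduction.*

*If $L$ is decidable then $G_L$ can be chosen residually finite.*

The usual complexity classes are closed under conjunctive reductions, so we obtain the following.

**Corollary 1.** *For each of the classes P, NP, coNP, PSPACE and EXPTIME there is a finitely presented, residually finite, solvable group whose word problem is complete for that class under logspace reductions.*

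The loss in (1) cannot be avoided by a better choice of machine. The groups of [8, 9] have nilpotent derived subgroup, and this alone is an obstruction.

**Theorem 2.** *Every finitely generated group with nilpotent derived subgroup has word problem in P/poly.*

By the Karp–Lipton theorem [7], such a word problem is not NP-hard unless the polynomial hierarchy collapses. Our groups have nilpotent *second* derived subgroup, so in this respect Theorem 1 is best possible unless the hierarchy collapses. We do not know whether derived length 3 can be achieved.

Several ingredients come from earlier work. From [8, 9] we take the idea of letting machine configurations span an abelian normal subgroup, with commutators supplying zero tests. From [9] we also take the idea of deriving residual finiteness from finite classes of configurations. Our proof of finite presentability builds on arguments of Baumslag [2] and Abels [1]. The main new ingredients are the use of Frobenius alongside these zero tests, and an encoding that keeps the whole word problem no harder than $L$.

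### 1.1 Preliminaries

Let $\mathbb N=\{0,1,2,\dots\}$. Groups act on the right, $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$. Unadorned tensor products and spans are over $\mathbb F_2$. A *conjunctive reduction* to $L$ either rejects its input, or outputs a list of words such that the input is a yes-instance exactly when they all lie in $L$.

For a binary word $w$, let $\langle w\rangle$ be the positive integer with binary expansion $1ww$. Put
$$A_\ell=\{\langle w\rangle : w\in L,\ |w|=\ell\}.$$

We use the rings
$$R=\mathbb F_2[x,x^{-1},(1+x)^{-1}],\qquad \hat R=\bigcup_{n\ge0}R^{1/2^n}.$$
The units of $R$ form the group $U=\{x^a(1+x)^b: a,b\in\mathbb Z\}\cong\mathbb Z^2$. The units of $\hat R$ have the same form with $a,b\in\mathbb Z[1/2]$. Each ring is spanned by its units, and squaring is an automorphism of $\hat R$. Throughout,
$$f=x(1+x),\qquad g=x+f^{-1}.$$

**Lemma 1.** *The ring $R$ is free over $\mathbb F_2[f,f^{-1}]$ with basis $1,x$, and free over $\mathbb F_2[g]$ with basis $1,x,x^2$.*

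**Proof.** We have $R=\mathbb F_2[x,f^{-1}]=\mathbb F_2[x,g]$, and
$$x^2+x+f=0,\qquad x^3+(1+g)x^2+gx+1=0.$$
So the stated elements generate. They are independent because the rational functions $f$ and $g$ have degrees 2 and 3. ∎

## 2 Nilpotent-by-abelian groups

We first prove Theorem 2. The point is that short words see only polynomially many generators of the derived subgroup.

**Proof of Theorem 2.** Let $G'$ be nilpotent of class at most $c$, where $c\ge1$, and fix an input length $n$. The ball of radius $n$ in the Cayley graph of the abelian group $G/G'$ has polynomial size. We take it as advice, together with a spanning tree. Its fundamental group $F$ is free of polynomial rank $r$, and reading labels gives a homomorphism $F/\gamma_{c+1}F\to G'$. An input word that is not a loop is rejected. A loop is rewritten as a word of length at most $n$ in the basis of $F$.

Sending the $i$th basis element to $1+X_i$ embeds $F/\gamma_{c+1}F$ in the units of the free ring $\mathbb Z\langle X_1,\dots,X_r\rangle$ modulo terms of degree greater than $c$ [11, Chapter 5]. This quotient has polynomial dimension. Products and integer powers of group elements are computable in it in polynomial time, the latter by the binomial theorem.

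Let $S_1$ be the set of images of the words of length at most $n$ that are trivial in $G$. Suppose inductively that $S_i$ is a finite set of elements that are trivial in $G$, have coefficients of polynomial bit length, and equal 1 modulo terms of degree at least $i$. The degree $i$ parts of such elements add under multiplication.

Choose $y_1,\dots,y_m\in S_i$ whose degree $i$ parts generate the same lattice as those of all of $S_i$. Polynomially many suffice. Indeed, a maximal independent family generates a sublattice of index $2^{\mathrm{poly}(n)}$ by Hadamard's inequality, and each further element chosen outside the current sublattice at least halves the index. Add $y_1,\dots,y_m$ to the advice.

Step $i$ of the algorithm receives an element $y$ and seeks integers $e_1,\dots,e_m$ such that $y\,y_1^{-e_1}\cdots y_m^{-e_m}$ has zero degree $i$ part. This is a linear system over $\mathbb Z$, solvable in deterministic polynomial time [6]. If there is no solution we reject, and otherwise we pass this product on. Let $S_{i+1}$ be the set of outputs on $S_i$. It satisfies the induction hypothesis.

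We accept if none of the $c$ steps rejects. Trivial words are accepted by construction. For any accepted word the last output is 1, so the word is a product of elements that are trivial in $G$. ∎

## 3 Abels groups

**Definition 1.** For a commutative $\mathbb F_2$-algebra $K$, let $\mathrm{Aff}(K)$ be the group of maps
$$e_0\mapsto ue_0+re_1,\qquad e_1\mapsto e_1\qquad (u\in K^\times,\ r\in K)$$
of the free module $Ke_0\oplus Ke_1$. Put $H(K)=\mathrm{Aff}(K)\times\mathrm{Aff}(K)$. It acts on $V(K)=K^2\otimes_KK^2$, which has basis $e_{00},e_{01},e_{10},e_{11}$.

The group $V(K)\rtimes H(K)$ is Abels' group of $4\times4$ matrices over $K$. We write $\tau(u,v)$ for the diagonal elements of $H(K)$. We write $\alpha(r)$ and $\beta(r)$ for the maps $e_0\mapsto e_0+re_1$ in the first and second factor.

The case $n=1$ of the next lemma is known; see [5, 15]. We need all $n$, and we adapt the arguments of [1, 2].

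**Lemma 2.** *For every $n\ge1$ the group $V(R)^n\rtimes H(R)$ is finitely presented.*

**Proof idea.** Apart from the centre, the root subgroups are handled by Baumslag's trick. Conjugation by the diagonal spreads one commutator relation over a whole pair of root subgroups, unless their weights are opposite. The two opposite pairs produce the centre, and its relations follow from the others.

**Proof details.** We first show that $R^n\rtimes U$ has the presentation
$$\langle a_1,\dots,a_n,s,t\mid [s,t]=a_i^2=[a_i,a_j]=[a_i,a_j^s]=1,\ a_i^t=a_ia_i^s\rangle .$$
Suppose the elements $a_i^{s^p}$ with $0\le p\le m$ all commute, as they do for $m=1$. Then so do those with $1\le p\le m+1$. Conjugating $[a_i,a_j^{s^m}]=1$ by $t$ gives
$$[a_ia_i^s,\ a_j^{s^m}a_j^{s^{m+1}}]=1,$$
and hence $[a_i,a_j^{s^{m+1}}]=1$. By induction the $a_i^{s^p}$, $p\in\mathbb Z$, generate an abelian group. Conjugation by $t$ maps this group into itself, so the normal closure of the $a_i$ is an ascending union of abelian groups. As a module it satisfies $2=0$ and $t=1+s$. It is therefore a quotient of $R^n$, which proves the claim.

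For $y\in R^n$ write $a(y),b(y),c(y)$ for the elements $ye_{00},ye_{01},ye_{10}$ of $V(R)^n$. Conjugation by $\tau(u,v)$ multiplies the arguments of $\alpha,\beta,a,b,c$ by the respective *weights*
$$u^{-1},\quad v^{-1},\quad uv,\quad u,\quad v.$$
Each of these five subgroups, together with the diagonal $U\times U$, generates a group isomorphic to $(R\rtimes U)\times U$ or $(R^n\rtimes U)\times U$. Amalgamate these five finitely presented groups over the diagonal. Now consider the relations
$$a(y)^{\alpha(r)}=a(y)c(ry),\qquad a(y)^{\beta(r)}=a(y)b(ry), \tag{3}$$
and the relations saying that each of the pairs
$$(\alpha,\beta),\ (\alpha,c),\ (\beta,b),\ (a,b),\ (a,c),\ (b,c) \tag{4}$$
commutes elementwise. Impose only the finitely many instances in which every argument is 1 or a standard basis vector. Call the resulting group $\tilde G$. It maps naturally to $V(R)^n\rtimes H(R)$.

For each of the eight pairs in (3) and (4), the two weights define an automorphism of $U\times U$. So conjugation gives all instances in which the two arguments are multiplied by arbitrary units. Since units span $R$, all of (4) holds in $\tilde G$. Using (4), we extend (3) additively, first in $y$ and then in $r$.

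Put $P(y,r)=[b(y),\alpha(r)]$ and $P'(y,r)=[c(y),\beta(r)]$. Then
$$a(y)^{\beta(s)\alpha(r)}=a(y)c(ry)b(sy)P(sy,r),$$
$$a(y)^{\alpha(r)\beta(s)}=a(y)b(sy)c(ry)P'(ry,s).$$
The left sides agree, so $P(sy,r)=P'(ry,s)$. Setting $r$ or $s$ equal to 1 shows that
$$P(y,r)=P'(y,r)=\zeta(ry),\qquad\text{where }\zeta(y)=P(y,1).$$

By (4), the expression $\zeta(y)=[b(y),\alpha(1)]$ shows that $\zeta(y)$ commutes with $\beta$ and $c$. The expression $\zeta(y)=[c(y),\beta(1)]$ shows that it commutes with $\alpha$ and $b$. Conjugation by $a(y')$ fixes $b(y)$ and sends $\alpha(1)$ to $\alpha(1)c(y')^{-1}$, so it fixes $\zeta(y)$ too. Finally $\zeta(y)^{\tau(u,v)}=P(uy,u^{-1})=\zeta(y)$.

Thus $\zeta(y)$ is central, and consequently additive in $y$. Sending $ye_{11}$ to $\zeta(y)$ now defines a homomorphism from $V(R)^n\rtimes H(R)$ onto $\tilde G$ that is inverse to the natural map. ∎

The module $V(R)$ is generated by $e_{00}$. The next lemma lets us use one copy of it for each counter of a machine.

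**Lemma 3.** *For $i=1,2$ let $V_i$ be a cyclic $\mathbb F_2H_i$-module such that $V_i^n\rtimes H_i$ is finitely presented for every $n\ge 1$. Then $(V_1\otimes V_2)^n\rtimes(H_1\times H_2)$ is finitely presented for every $n\ge1$.*

**Proof.** Let $v_i$ generate $V_i$. Each $H_i$ is a retract of a finitely presented group, so is finitely presented. Map the free product of $H_1$ with the free group on $e,e'$ onto $V_1^2\rtimes H_1$, by $e\mapsto(v_1,0)$ and $e'\mapsto(0,v_1)$. The kernel is normally generated by finitely many relators. These are words in the conjugates $e^h,e'^h$, where $h$ ranges over some finite set $E\subseteq H_1$ containing 1. Let $V_E$ be the span of $v_1E$.

The group $B=(V_E\otimes V_2)^n\rtimes H_2$ is finitely presented, because $V_E\otimes V_2$ is a finite power of $V_2$. Write $(\cdot)_i$ for the $i$th of the $n$ summands, and put $a_i=(v_1\otimes v_2)_i$. Amalgamate $B$ with $H_1\times H_2$ over $H_2$, and add the relations
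$$(v_1h\otimes v_2)_i=a_i^h\qquad(h\in E,\ 1\le i\le n).$$
The result is a finitely presented group $\tilde G$, generated by $H_1\times H_2$ and the $a_i$. It maps onto the group in the statement.

Fix $i,i'$ and $h_2,h_2'\in H_2$. Under the substitution $e\mapsto a_i^{h_2}$, $e'\mapsto a_{i'}^{h_2'}$, each relator becomes the image of zero under the homomorphism
$$V_E^2\to\tilde G,\qquad (v,v')\mapsto(v\otimes v_2h_2)_i\,(v'\otimes v_2h_2')_{i'}.$$
So the substitution extends to $V_1^2\rtimes H_1$. It follows that all $(H_1\times H_2)$-conjugates of the $a_i$ commute. They generate an $\mathbb F_2[H_1\times H_2]$-module in which each $a_i$ is killed by the annihilators of both $v_1$ and $v_2$. This module is a quotient of $(V_1\otimes V_2)^n$, so the map from $\tilde G$ is an isomorphism. ∎

## 4 Counter machines

**Definition 2.** A *counter machine* has finitely many states, counters $1,\dots,k$, and finitely many *commands* $(q,a,Z,q',a')$. Here $q,q'$ are states, $Z$ is the set of *tested* counters, and $a,a'\in\mathbb N^k$ vanish on $Z$. A *configuration* is a pair $(q;v)$ with $v\in\mathbb N^k$. The command gives an edge
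$$(q;a+v)\to(q';a'+v)$$
for every $v\in\mathbb N^k$ that vanishes on $Z$.

We think of counters as holding tokens. Deterministic machines that increment, decrement and test for zero compute all partial recursive functions [12].

A group word can describe any configuration, including one that occurs in no sensible computation. We therefore need a machine whose entire configuration graph is under control. We obtain one by conserving tokens.

Start with a deterministic machine $M$, with counters $C_1,\dots,C_r$, that receives $(\ell,j)$ in $C_1,C_2$. Let $\mathrm{need}(\ell,j)$ be the supremum of $C_1+\dots+C_r$ over its run, and put $b_\ell=\mathrm{need}(\ell,0)$. We choose $M$ so that:

- for $j\ge1$, it halts if and only if $j\in A_\ell$;
- $j+\mathrm{need}(\ell,j)\le b_\ell$ for every $j\in A_\ell$;
- if $L$ is decidable then $b_\ell$ is finite.

For $j\geq 1$ we simply run a machine that accepts these pairs. For $j=0$ and decidable $L$, the machine computes the largest value of $j'+\mathrm{need}(\ell,j')$ over $j'\in A_\ell$, writes it in a counter and halts. For $j=0$ and undecidable $L$, it increments a counter forever.

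Add counters $X,X',Y,Y',P$. The *totals* of a configuration $c$ are
$$\ell(c)=X+X',\qquad j(c)=Y+Y',\qquad p(c)=P+C_1+\dots+C_r.$$
A configuration is *clean* if all counters other than $X,Y,P$ are zero, and we then write it as $(q;\ell,j,p)$. Let $\Pi$ be the following deterministic program, which begins in state $\mathsf{start}$.

1. Move all tokens from $X$ to $X'$ and from $Y$ to $Y'$. This involves zero tests of $X$ and $Y$.
2. Move them back one at a time. With each token returned to $X$, move a token from $P$ to $C_1$. With each token returned to $Y$, move a token from $P$ to $C_2$.
3. Run $M$, taking a token from $P$ for each increment and returning one for each decrement.

If a token is needed and a zero test finds $P$ empty, then $\Pi$ returns all tokens to $X,Y,P$ and stops in state $\mathsf{more}$. If $M$ halts, then $\Pi$ returns all tokens and stops in state $\mathsf{mark}$ when $Y\ne0$, and in a dead state when $Y=0$.

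Every command of $\Pi$ preserves all three totals. The run from $(\mathsf{start};\ell,j,p)$ ends at $(\mathsf{more};\ell,j,p)$ exactly when $p<\mathrm{need}(\ell,j)$. It ends at $(\mathsf{mark};\ell,j,p)$ exactly when $j\in A_\ell$ and $p\ge\mathrm{need}(\ell,j)$.

Our machine consists of $\Pi$ and two further commands:
$$\textit{slide}:\quad(\mathsf{start};\ell,j,p+1)\to(\mathsf{start};\ell,j+1,p),$$
$$\textit{grow}:\quad(\mathsf{more};\ell,0,p)\to(\mathsf{start};\ell,0,p+1).$$
Slide tests all counters except $X,Y,P$. Grow tests all counters except $X,P$. The clean configurations in state $\mathsf{mark}$ are called *marked*.

The *layer* $(\ell,b)$ consists of the configurations with $\ell(c)=\ell$ and $j(c)+p(c)=b$. Its size is polynomial in $\ell+b$. Only grow edges join different layers, and there is exactly one of them between layers $(\ell,b)$ and $(\ell,b+1)$.

For a set $S$ of counters, let $\Gamma_S$ be the undirected graph formed by the commands whose tested counters all lie in $S$. Let $K_\ell$ be the component of $(\mathsf{start};\ell,0,0)$ when $S$ contains every counter.

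**Lemma 4.** *Let $C$ be a component of $\Gamma_S$ that meets a layer $(\ell,b)$ with $b\le B$.*

(a) *The part of $C$ in the layers $(\ell,0),\dots,(\ell,B+2)$ is connected.*

(b) *If $C$ meets layer $(\ell,B+2)$, then $S$ contains every counter, $B+1<b_\ell$, and $C=K_\ell$.*

(c) *The values $j(c)$ of the marked configurations $c\in K_\ell$ form exactly the set $A_\ell$.*

(d) *If $L$ is decidable then $C$ is finite.*

**Proof.** A simple path cannot cross twice between the same two layers. This proves (a).

Next let $c_0$ be a clean configuration in state $\mathsf{more}$ or $\mathsf{mark}$, with totals $(\ell,j,p)$. We claim the following.

> $(*)$ Suppose a path in $\Gamma_S$ joins $c_0$ to a clean $\mathsf{start}$ configuration without using a grow edge at $c_0$. Then the run of $\Pi$ from $(\mathsf{start};\ell,j,p)$ ends at $c_0$, and all its edges lie in $\Gamma_S$.

Make the path simple and stop it at its first clean $\mathsf{start}$ configuration. As $\Pi$ is deterministic, the component of $c_0$ under $\Pi$-edges is a tree directed towards $c_0$. In particular it contains no other configuration in state $\mathsf{more}$. Slide and grow edges touch only clean $\mathsf{start}$ and $\mathsf{more}$ configurations, so the path consists of $\Pi$-edges of this tree. These preserve totals, and the claim follows.

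For $b<b_\ell$ the run from $(\mathsf{start};\ell,0,b)$ ends in state $\mathsf{more}$. Using grow and slide edges, we see that $K_\ell$ contains $(\mathsf{start};\ell,j,p)$ whenever $j+p\le b_\ell$.

In case (b), a simple path passes through layer $(\ell,B+1)$ from $(\mathsf{start};\ell,0,B+1)$ to $(\mathsf{more};\ell,0,B+1)$. By $(*)$ we have $B+1<b_\ell$, and the corresponding run lies in $\Gamma_S$. That run tests $X$ and $P$, and grow tests every other counter. So $S$ contains every counter and $C=K_\ell$.

For (c), $(*)$ shows that every marked $c\in K_\ell$ has $j(c)\in A_\ell$. Conversely, if $j\in A_\ell$ then $(\mathsf{start};\ell,j,\mathrm{need}(\ell,j))$ lies in $K_\ell$, and its run ends at a marked configuration.

Part (d) follows from (b) by taking $B\ge b_\ell$. ∎

## 5 Sums of units

Our algorithm will meet elements of $\hat R$ given as sums
$$h=\sum_{i=1}^s x^{a_i}(1+x)^{b_i}, \tag{5}$$
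with dyadic exponents written in binary. We cannot afford to expand them. For example, the single unit $(1+x)^{2^n-1}$ has $2^n$ monomials.

Instead we halve exponents, using the Cartier operators familiar from Christol's theorem [4]. Part (a) below then follows by the span computation of Raz and Shpilka [14], and part (c) is a rank argument in the manner of Nisan [13].

**Lemma 5.** *Let $h$ be given as in (5).*

(a) *We can decide in polynomial time whether $h=0$.*

(b) *Given also $d$ and $m$ in unary, we can decide in polynomial time whether $h$ is a sum of at most $m$ distinct monomials $x^j$ with $j\in\{0,\dots,2^d-1\}$, and list them if so.*

(c) *If $h=\sum_{w\in\Omega}x^{\langle w\rangle}$ for a set $\Omega\subseteq\{0,1\}^\ell$, then $|\Omega|\le2s$.*

**Proof.** Suppose first that all exponents are integers. Every $y\in R$ can be written uniquely as
$$y=(\Lambda_0y)^2+x(\Lambda_1y)^2,$$
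and the maps $\Lambda_0,\Lambda_1$ are linear. Write $b=2b'+\kappa$ with $\kappa\in\{0,1\}$. Then
$$x^a(1+x)^b=(x^a+\kappa x^{a+1})(1+x)^{2b'}.$$
So each $\Lambda_i$ sends this unit either to 0 or to a single unit $x^{a'}(1+x)^{b'}$, where $a'$ is $\lfloor a/2\rfloor$ or $\lceil a/2\rceil$.

Iterating gives a unique expansion
$$h=\sum_{0\le\nu<2^d}x^\nu\,h_{d,\nu}^{\,2^d}.$$
We call $h_{d,\nu}$ a *section of depth $d$*. It is obtained by applying the $\Lambda_i$ along the binary digits of $\nu$, lowest first. Each section is a sum of at most $s$ units, computable in polynomial time. All sections of depth $d$ lie in the span of the at most $2s$ units
$$x^{a}(1+x)^{\lfloor b_i/2^d\rfloor},\qquad a\in\{\lfloor a_i/2^d\rfloor,\lceil a_i/2^d\rceil\},\quad 1\le i\le s. \tag{6}$$

For (a), regard sections as formal sums of the units (6). The span of those of depth $d+1$ is the sum of the images, under $\Lambda_0$ and $\Lambda_1$, of the span of those of depth $d$. So Gaussian elimination maintains a basis with at most $2s$ members. Once $2^d$ exceeds every $|a_i|$ and $|b_i|$, all exponents in (6) lie in $\{-1,0,1\}$, and we evaluate the basis members directly. They all vanish if and only if $h=0$.

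For (b), use (a) to list the nonzero sections of depths $0,1,\dots,d$ in turn, extending only those that are nonzero. If $h$ has the required form then no list has more than $m$ members, so we reject if one does. The indices $\nu$ in the last list are the only possible exponents. We check the resulting identity by (a).

For (c), let $\nu(w)<2^\ell$ be the number with binary expansion $w$. The section of depth $\ell$ at $\nu(w)$ is $x^{2^\ell+\nu(w)}$ for each $w\in\Omega$. These are linearly independent and lie in the span of (6).

Finally consider dyadic exponents. Choose $e$ so that multiplication by $2^e$ makes them integers. For (a), test $h^{2^e}$. For (b) and (c), put $h'=\Lambda_0^e(h^{2^e})$, which is a sum of at most $s$ units of $R$. We have $h\in R$ if and only if $h=h'$. This can be tested by (a), and we then work with $h'$. ∎

## 6 Solvable groups efficiently encode languages

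We now construct $G_L$ from the machine of Section 4. Let $k$ be its number of counters.

### 6.1 Encoding

Let
$$T=\bigoplus_{\text{states }q}V(\hat R)\otimes V(R)\otimes V(R)^{\otimes k}.$$
We call the first tensor factor the *data* factor and the second the *scale* factor. The others are the *counter* factors. Let
$$Q=\big(H(\hat R)\times H(R)^{k+1}\big)\rtimes\langle\varphi\rangle .$$
Conjugation by the infinite order element $\varphi$ squares the matrix entries in $H(\hat R)$ and fixes the other copies of $H$. Each copy of $H$ acts on its own factor of $T$. The element $\varphi$ squares coordinates in the data factor and multiplies the scale factor by $f$. Thus the scale factor records how often the data has been squared.

**Lemma 6.** *The group $T\rtimes Q$ is finitely presented. Its second derived subgroup is nilpotent and metabelian. The group $Q$ is residually finite.*

**Proof.** Let $G_0$ be the subgroup obtained by replacing $\hat R$ by $R$ and omitting $\varphi$. It is finitely presented by Lemmas 2 and 3. Conjugation by $\varphi$ is an injective endomorphism of $G_0$, and the union of the groups $\varphi^nG_0\varphi^{-n}$ is $T\rtimes(H(\hat R)\times H(R)^{k+1})$. Hence $T\rtimes Q$ is an ascending HNN extension of $G_0$, and is finitely presented.

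The elements $\alpha(r),\beta(r)$ of all copies of $H$ generate an abelian group $A$. For $a\in A$, the operator $a-1$ strictly increases the number of subscripts 1 in a basis tensor. So $T\rtimes A$ is nilpotent and metabelian. It is normal, and the quotient is abelian-by-cyclic.

Every nonzero element of $\hat R$ survives in a finite field. To see this, raise it to a power $2^e$ that lies in $R$, and evaluate $x$ at an element of $\overline{\mathbb F}_2\setminus\{0,1\}$ that is not a zero of this power. The evaluation extends to $\hat R$ because finite fields are perfect, and it commutes with squaring. These maps, together with $Q\to\langle\varphi\rangle$, show that $Q$ is residually finite. ∎

Two basis vectors of $V$ play a special role. We call $o=e_{01}$ *open* and $z=e_{11}$ *shut*. An element of $H$ acts on them by
$$o\mapsto uo+rz,\qquad z\mapsto z. \tag{7}$$
Thus the coordinate of an open factor can be multiplied by ring elements, while that of a shut factor cannot be changed by $H$. This will implement zero tests.

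**Definition 3 (encoding of configurations).** A *sector* is a triple $\sigma=(\lambda,\varepsilon,n)$. Here $\lambda$ assigns one of the four basis vectors to each tensor factor, $\varepsilon=(\varepsilon_0,\dots,\varepsilon_k)\in\{0,1\}\times\{0,1,2\}^k$, and $n\in\mathbb Z$. For $r\in\hat R$ and a configuration $c=(q;v)$, put
$$[r,c]_\sigma=r\lambda_{\rm data}\otimes f^nx^{\varepsilon_0}\lambda_{\rm scale}\otimes g^{v_1}x^{\varepsilon_1}\lambda_1\otimes\dots\otimes g^{v_k}x^{\varepsilon_k}\lambda_k$$
in the summand of $T$ indexed by $q$.

By Lemma 1, each $t\in T$ is uniquely a finite sum $\sum_{\sigma,c}[r_{\sigma,c},c]_\sigma$. The action of $\varphi$ is
$$[r,c]_{(\lambda,\varepsilon,n)}\mapsto[r^2,c]_{(\lambda,\varepsilon,n+1)}.$$

### 6.2 The simulation

For a set $Z$ of counters, let $\lambda^Z$ be shut on the scale factor and on $Z$, and open elsewhere. Let $\mu$ be open on $X,Y,P$ and shut elsewhere. For a command, let $\delta$ be the amount by which it increases $j(c)$. So $\delta=1$ for slide, and $\delta=0$ otherwise.

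Let $W$ be the $Q$-submodule of $T$ generated by the elements
$$[x^\delta,(q;a)]_{(\lambda^Z,\varepsilon,0)}+[1,(q';a')]_{(\lambda^Z,\varepsilon,0)}, \tag{8}$$
$$[1,(\mathsf{mark};0)]_{(\mu,\varepsilon,0)}, \tag{9}$$
for all commands $(q,a,Z,q',a')$ and all $\varepsilon$. We define
$$G_L=(T/W)\rtimes Q.$$
There are finitely many elements (8) and (9). So by Lemma 6, $G_L$ is finitely presented, has derived length at most 4, and has nilpotent second derived subgroup.

Call a sector $\sigma=(\lambda,\varepsilon,n)$ *live* if every factor is open or shut, and the scale factor is shut. In that case let $\Gamma_\sigma=\Gamma_S$, where $S$ is the set of shut counters. Otherwise let $\Gamma_\sigma$ be the graph on configurations with no edges. We say that *marks are on* in $\sigma$ if it is live and $\lambda$ is shut wherever $\mu$ is.

For a component $C$ of $\Gamma_\sigma$, put
$$J_\sigma(C)=\begin{cases}\{j(c):c\in C\text{ marked}\}&\text{if marks are on},\\ \emptyset&\text{otherwise.}\end{cases}$$
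For $t=\sum[r_{\sigma,c},c]_\sigma$, put
$$t_{\sigma,C}=\sum_{c\in C}r_{\sigma,c}\,x^{j(c)2^n}.$$

**Lemma 7.** *An element $t\in T$ lies in $W$ if and only if, for every sector $\sigma=(\lambda,\varepsilon,n)$ and every component $C$ of $\Gamma_\sigma$,*
$$t_{\sigma,C}\in\operatorname{span}\{x^{j2^n}:j\in J_\sigma(C)\}. \tag{10}$$

**Proof idea.** The consequences of (8) identify all configurations of a component, up to a known power of $x$. A consequence of (9) kills just one monomial, since its data factor is shut. Applying $\varphi$ copies these relations to a different sector, so the doubled relations never interfere with the original ones.

**Proof details.** Let $W'$ be the span of the elements
$$[rx^{\delta2^n},c]_\sigma+[r,c']_\sigma\qquad(r\in\hat R,\ c\to c'\text{ an edge of }\Gamma_\sigma), \tag{11}$$
$$[1,c]_\sigma\qquad(c\text{ marked, marks on in }\sigma). \tag{12}$$
We show that $W=W'$.

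By (7), and because units span the ring, the group algebra of a copy of $H$ can multiply an open factor by any ring element. It can also shut that factor, by means of $\alpha(1)-1$. To obtain (11) for an edge $(q;a+v)\to(q';a'+v)$, start from (8) with the same $\varepsilon$. Multiply each counter factor $i\notin Z$ by $g^{v_i}$, and the data factor by $r^{2^{-n}}$. Shut the factors that are shut in $\sigma$, and apply $\varphi^n$. The same procedure, leaving the data factor alone, obtains (12) from (9). Hence $W'\subseteq W$.

Conversely, $W'$ contains (8) and (9), so it suffices to check that $W'$ is $Q$-invariant. The maps $\varphi^{\pm1}$ permute the elements (11) and (12). A copy of $H$ fixes such an element if its factor is shut. If the factor is open, the image is a sum of two ring multiples of the element, in one of which that factor has been shut. Shutting a factor removes no edges and turns no marks off.

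It remains to consider these multiples. An open data factor occurs only in (11), where multiplication just changes $r$. An open counter $i$ is not tested by the command in (11), and is one of $X,Y,P$ in (12). Multiplication replaces $g^{v_i}x^{\varepsilon_i}$ by a sum of terms $g^{v_i'}x^{\varepsilon_i'}$, in the same way in both terms of (11). The result is a sum of elements of the same kind. Thus $W=W'$.

In particular $W$ is a direct sum over the pairs $(\sigma,C)$. Since $j(c')=j(c)+\delta$ along each edge, the map $t\mapsto t_{\sigma,C}$ kills (11). Since $C$ is connected, the elements (11) span its kernel on the summand belonging to $(\sigma,C)$. It sends (12) to $x^{j(c)2^n}$. This gives (10). ∎

### 6.3 Proof of main result

We generate $G_L$ by $\varphi$, by the tensor $e_{00}\otimes\dots\otimes e_{00}$ in each summand of $T$, and by the elements
$$\tau(x,1),\ \tau(1+x,1),\ \tau(1,x),\ \tau(1,1+x),\ \alpha(1),\ \beta(1)$$
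in each copy of $H$. Any other finite generating set gives a logspace equivalent word problem.

**Reducing $L$ to the word problem.** Let $|w|=\ell$. Let $\sigma_0$ be the sector in which every factor is shut, $\varepsilon=0$ and $n=0$. Consider
$$t_w=[x^{\langle w\rangle},(\mathsf{start};\ell,0,0)]_{\sigma_0}.$$
By Lemmas 7 and 4(c), $t_w$ is trivial in $G_L$ exactly when $\langle w\rangle\in A_\ell$, that is, when $w\in L$.

To write $t_w$ as a word, begin with a fixed word for $[1,(\mathsf{start};0,0,0)]_{(\lambda,0,0)}$, where $\lambda$ is open on the data factor and on $X$, and shut elsewhere. In the data copy of $H$ we have
$$\tau(x^{2a+i},1)=\varphi^{-1}\,\tau(x^a,1)\,\varphi\ \tau(x,1)^i .$$
Reading the digits of $1ww$ therefore gives a word of length $O(\ell+1)$ for $\tau(x^{\langle w\rangle},1)$. Conjugate by it.

Next multiply the $X$ factor by $g^\ell=\sum_i\binom{\ell}{i}x^{\ell-i}f^{-i}$. This means taking a product of at most $\ell+1$ conjugates by diagonal elements, each of length $O(\ell+1)$. Finally shut the two open factors by taking commutators with their elements $\alpha(1)$. The resulting word has length $O((\ell+1)^2)$. It is computable in logspace, with the parities of the binomial coefficients given by Lucas' theorem.

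**Reducing the word problem to $L$.** Take a word of length $N$ and read it in $T\rtimes Q$. It equals $\gamma t$, where $\gamma\in Q$ is the product of its letters from $Q$. The element $t\in T$ is a sum of at most $N$ terms, each a generator of $T$ acted on by a word in $Q$ of length at most $N$.

In a word in $Q$ of that length, move all occurrences of $\varphi^{\pm1}$ to the left. This squares, or takes square roots of, the entries of each data letter at most $N$ times. So every matrix entry in the data copy of $H$ is a sum of $O(N)$ units whose exponents have $O(N)$ binary digits. In the other copies the same holds with integer exponents of absolute value at most $N$. By Lemma 5(a) we can test whether $\gamma=1$, and we reject if it is not.

Multiplication by $x^{\pm1}$ and $(1+x)^{\pm1}$ is given by fixed matrices in the bases of Lemma 1. Hence the scale and counter coordinates can be expanded in these bases in polynomial time, with exponents of absolute value $O(N)$. Since $k$ is fixed, we obtain $t$ as a sum of polynomially many terms $[u,c]_{(\lambda,\varepsilon,n)}$. Here $u$ is a unit with exponents of $O(N)$ digits, and $|n|$ and all counter values are $O(N)$.

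Choose $B=O(N)$ bounding $j(c)+p(c)$ for these terms. For each sector and each $\ell$ that occurs, search $\Gamma_\sigma$ in the layers $(\ell,0),\dots,(\ell,B+2)$. By Lemma 4(a), this sorts the terms into their components in polynomial time. For each component $C$ that occurs, form
$$h=(t_{\sigma,C})^{2^{-n}},$$
a sum of $s$ units for some polynomially bounded $s$. Condition (10) says that $h\in\operatorname{span}\{x^j:j\in J_\sigma(C)\}$. There are three cases.

*Case 1: marks are off.* We test $h=0$ by Lemma 5(a).

*Case 2: marks are on and $C$ does not meet layer $(\ell,B+2)$.* The search has found all of $C$, so we know the set $J_\sigma(C)\subseteq\{0,\dots,B+1\}$. Lemma 5(b) decides (10).

*Case 3: marks are on and $C$ meets layer $(\ell,B+2)$.* By Lemma 4(b) and (c), $J_\sigma(C)=A_\ell$. If (10) holds then Lemma 5(c) shows that $h$ has at most $2s$ monomials. Apply Lemma 5(b) with $d=2\ell+1$ and $m=2s$. Reject unless $h=\sum_{w\in\Omega}x^{\langle w\rangle}$ for some $\Omega\subseteq\{0,1\}^\ell$. Otherwise (10) holds exactly when $\Omega\subseteq L$.

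We reject if any test fails, and otherwise output the words of all the sets $\Omega$. By Lemma 7 this is a polynomial time conjunctive reduction.

**Residual finiteness.** Let $L$ be decidable. Elements outside $T/W$ survive in $Q$, which is residually finite by Lemma 6. So let $t\in T\setminus W$. Choose $\sigma=(\lambda,\varepsilon,n)$ and $C$ for which (10) fails, and let $E$ be the span on its right side.

The component $C$ is finite, by Lemma 4(d) or because $\Gamma_\sigma$ has no edges. Hence $E$ is finite. As in the proof of Lemma 6, there is a homomorphism $\pi$ from $\hat R$ onto a finite field $\mathbb F$ that does not kill the nonzero element $\prod_{y\in E}(t_{\sigma,C}+y)$. Then $\pi(t_{\sigma,C})\notin\pi(E)$.

Choose a positive multiple $\rho$ of $[\mathbb F:\mathbb F_2]$ that exceeds $|n'-n|$ for every sector $(\lambda',\varepsilon',n')$ occurring in $t$. Choose $B$ greater than every counter value in $C$. Let $\bar T$ be the quotient of $T$ in which the coefficient rings of the data, scale and counter factors are replaced by
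$$\mathbb F,\qquad R/(f^\rho-1),\qquad R/(g^B),$$
respectively. This is a finite $Q$-module.

Define a linear map $\Psi:T\to\mathbb F$ by
$$\Psi\big([r,c]_{\sigma'}\big)=\pi\big(rx^{j(c)2^n}\big)$$
when $c\in C$ and $\sigma'=(\lambda,\varepsilon,n')$ with $n'\equiv n\pmod\rho$, and by zero otherwise. By Lemma 1 and the choice of $B$, it factors through $\bar T$.

All these sectors $\sigma'$ have the same graph and marks as $\sigma$, and $\pi(x^{2^{n'}})=\pi(x^{2^n})$. So $\Psi$ kills the elements (11) and sends the elements (12) into $\pi(E)$. Thus $\Psi(W)\subseteq\pi(E)$, whereas the choice of $\rho$ gives $\Psi(t)=\pi(t_{\sigma,C})\notin\pi(E)$.

It follows that $t$ is nonzero in the finite module $\bar T/\bar W$, where $\bar W$ is the image of $W$. Hence $t$ survives in the finite quotient $(\bar T/\bar W)\rtimes\bar Q$ of $G_L$, where $\bar Q$ is the image of $Q$ in the automorphism group of this module. This completes the proof of Theorem 1. ∎
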